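\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,esint}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\PR}{{\bf Prob}}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\bcal}{\mathcal{B}}
\newcommand{\dcal}{\mathcal{D}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\mcal}{\mathcal{M}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\xcal}{\mathcal{X}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Poi}{\operatorname{Poi}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}

\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{prop}{{\sc Proposition}}
\newtheorem{cor}[prop]{{\sc Corollary}}
\newtheorem{lem}[prop]{{\sc Lemma}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

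\title[Microscopic large deviations for zeros]
{Microscopic large deviations for zeros of Gaussian and $P(\phi)_2$ random polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an LDP (large deviation principle) of speed $N$ for the local statistics of the zeros of Gaussian and $P(\phi)_2$ random polynomials of degree $N$, and of random holomorphic sections over any compact Riemann surface. The rate function is an explicit free energy of stationary point processes. Each of its minimizers determines $P$ up to scaling, so the local statistics of an interacting ensemble are never Gaussian. For a convex action the minimizer is unique, and the zeros have a scaling limit. In particular, the zeros of the Gaussian entire function are the only extremal of a sharp entropy--energy inequality, which also gives their entropy exactly. An LDP of speed $N^m$ holds for simultaneous zeros in every dimension $m$ and every codimension.
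\end{abstract}

\maketitle

This article determines the large deviations of the zeros of a random polynomial at the scale of the distance between neighboring zeros. At the macroscopic scale, Zeitouni and Zelditch \cite{ZZ} proved an LDP of speed $N^2$ for the empirical measure of zeros of a Gaussian polynomial of degree $N$. Feng and Zelditch \cite{FZ} introduced the interacting $P(\phi)_2$ ensembles and found that they obey the same LDP, in which $P$ leaves no trace. This raises the question of whether the interaction affects the zeros at all, and if so, what law replaces the Gaussian one. We show that $P$ enters at speed $N$, and we compute the rate function. The result is new in the Gaussian case as well.

We first describe the ensembles. Let $(L,h)$ be a Hermitian holomorphic line bundle over a compact connected complex manifold $X$ of dimension $m$. Locally $h=e^{-\phi}$, and we assume that $\omega=\frac{i}{2\pi}\partial\bar\partial\phi$ is smooth and positive. Polynomials of degree $N$ are the sections of $L^N$ for $L=\ocal(1)\to\CP^1$. Distances and norms on $X$ are taken in the dilated metric $N\omega$, and we put
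$$dV=\frac{(N\omega)^m}{m!},\qquad V=V_N=\int_XdV,\qquad |s|=|s|_{h^N},\qquad \|s\|^2=\int_X|s|^2dV .$$
When $m=1$, a section has $V=N\deg L$ zeros, that is, one per unit area. The $P(\phi)_2$ measure on $H^0(X,L^N)$ is
\begin{equation}\label{GL}
\gamma_N=\Xi_N^{-1}e^{-S(s)}ds,\qquad S(s)=\int_XP_N(|s|^2)\,dV ,
\end{equation}
where Lebesgue measure $ds$ is normalized so that the Gaussian $\gamma_N^0=e^{-\|s\|^2}ds$ has mass one. The $P_N$ are real polynomials of bounded degree without constant term, and
\begin{equation}\label{HYP}
P_N\to P \text{ coefficientwise},\qquad P_N(x)\ge x-C\quad (x\ge0).
\end{equation}
The main case is $P_N=P$. Multiplying $s$ by a constant does not move its zeros, so every nonconstant semi-bounded $P$ is covered. The dependence on $N$ accommodates the normalization of \cite{FZ}; see \S\ref{EXAMPLE}. A kinetic term only changes the linear coefficient of $P_N$, since the Bochner--Kodaira formula for the Chern connection gives
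\begin{equation}\label{BK}
\|\nabla s\|^2=2\pi m\|s\|^2,\qquad s\in H^0(X,L^N).
\end{equation}

To record local statistics, fix a Borel field of $\omega$-unitary frames $e(x):\C^m\to T_xX$, continuous outside a closed null set, and put $\Phi_x(z)=\exp_x(N^{-1/2}e(x)z)$. Let $s=(s^1,\dots,s^r)$ consist of $r\le m$ independent samples of $\gamma_N$. For large $N$ their common zero set is almost surely smooth, and we discard the exceptional $s$. Let $Z_x$ be $2(m-r)$-dimensional volume on $\Phi_x^{-1}\{s=0\}\cap B_{c\sqrt N}$, where $B_R=\{|z|<R\}$ and $c$ is the injectivity radius of $\omega$. For $r=m$ it is a counting measure. It belongs to the space $\xcal$ of Radon measures on $\C^m$, with the vague topology. The {\it empirical field} of zeros is
\begin{equation}\label{EMP}
\sigma_N(s)=\frac1V\int_X\delta_{Z_x}\,dV(x)\in\mcal(\xcal),
\end{equation}
where $\mcal$ denotes probability measures with the weak topology. Thus $\sigma_N(s)$ gives the frequency of every local pattern among the zeros of $s$. We write $\PR_N$ for its law. An LDP with speed $V$ and rate $I$ means that for Borel sets $E$,
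$$-\inf_{E^\circ}I\le\liminf\frac1V\log\PR_N(E)\le\limsup\frac1V\log\PR_N(E)\le-\inf_{\bar E}I .$$
The rate is {\it good} if its sublevel sets are compact \cite{DZ}.

\subsection{Statement of results}

Let $\sigma$ be the law of a stationary point process $Z$ of intensity one in $\C$. The rate function has three ingredients.

The first is the specific relative entropy with respect to the Poisson process $\Poi$ of intensity one. If $\Ent_K(\sigma)$ is the relative entropy of the restrictions of $\sigma$ and $\Poi$ to $K$, and $K_\ell$ is the open centered cube of side $\ell$, then $\ent(\sigma)=\lim_{\ell\to\infty}\ell^{-2}\Ent_{K_\ell}(\sigma)$; see \cite{GZ}.

The second is the renormalized Coulomb energy. We write it in the heat kernel form, used for periodic configurations in \cite{PS}:
\begin{equation}\label{W}
\begin{gathered}
W(\sigma)=\frac12\int_0^\infty\big(v_\sigma(t)-1+e^{-t}\big)\frac{dt}t,\\
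v_\sigma(t)=\E\sum_{\zeta\in Z\cap K_1}\ \sum_{\zeta'\in Z}e^{-t|\zeta-\zeta'|^2}-\frac\pi t .
\end{gathered}
\end{equation}
The number $v_\sigma(t)$ is a multiple of the variance of $\sum_\zeta e^{-2t|\zeta|^2}$, so $v_\sigma(t)\ge\max(0,1-\pi/t)$. Hence $W$ is well defined and bounded below.

The third is the electrostatic potential. An ergodic $\sigma$ {\it has a potential} if there is an integrable function $U(Z)$ of mean zero such that, almost surely, $z\mapsto U(Z-z)$ has Laplacian $2\pi(Z-dz)$; compare \cite{SWY}. By Jensen's formula and the ergodic theorem it is unique, and
\begin{equation}\label{U}
U=\lim_{R\to\infty}\int_{B_R}\Big(\log\frac{|\zeta|}R+\frac{R^2-|\zeta|^2}{2R^2}\Big)(Z-d\zeta).
\end{equation}
For such $\sigma$ we define the free energy
\begin{equation}\label{F}
\fcal_P(\sigma)=\ent(\sigma)+W(\sigma)+\inf_{\lambda>0}\big\{\E\,P(\lambda e^{2U})-\log\lambda\big\}.
\end{equation}
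On all other ergodic laws, and on non-stationary laws, we put $\fcal_P=\infty$. On a stationary law, $\fcal_P$ is the average of its values on the ergodic components.

\begin{maintheo}\label{MAIN}
Let $X$ be a compact Riemann surface and let $\gamma_N$ be given by \eqref{GL}--\eqref{HYP}. Then $\{\PR_N\}$ satisfies an LDP with speed $V=N\deg L$ and good rate function $\fcal_P-\min\fcal_P$. Moreover,
$$\frac1V\log\Xi_N\longrightarrow1+\frac12\log2-\min\fcal_P .$$
\end{maintheo}

Formula \eqref{F} is special to one variable, but the LDP is not.

\begin{maintheo}\label{HIGHER}
For every $1\le r\le m$, the sequence $\{\PR_N\}$ satisfies an LDP with speed $V=N^mc_1(L)^m/m!$. The rate function, given by \eqref{CONTR}, is good and depends only on $m$, $r$ and $P$.
\end{maintheo}

We return to Riemann surfaces and describe the minimizers.

\begin{maintheo}\label{MIN}
{\rm (a)} Suppose that $t\mapsto P(t^2)$ is convex on $\R$. Then $\fcal_P$ has a unique minimizer $\sigma_P$, which is ergodic. On every compact Riemann surface, $\sigma_N(s)$ lies outside a given neighborhood of $\sigma_P$ with exponentially small probability, and $\sigma_N(s)\to\sigma_P$ almost surely.

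{\rm (b)} Let $P_0,P_1$ be any two potentials, convex or not. If $\fcal_{P_0}$ and $\fcal_{P_1}$ have a common minimizer, then $P_1(x)=P_0(\lambda x)$ for some $\lambda>0$.
\end{maintheo}

For $P(x)=x$ the minimizer is the zero process $\sigma_{\rm GEF}$ of the Gaussian entire function
\begin{equation}\label{GEF}
F=\sum_{j\ge0}\xi_je_j,\qquad e_j(z)=\sqrt{\pi^j/j!}\;z^j,
\end{equation}
where the $\xi_j$ are independent standard complex Gaussians. By (b), it is never a minimizer when $\deg P\ge2$. We also obtain a description of $\sigma_{\rm GEF}$ that does not mention analytic functions.

\begin{cor}\label{INEQ}
Every ergodic point process $\sigma$ with a potential $U$ satisfies
$$\ent(\sigma)+W(\sigma)+\log\E\,e^{2U}\ \ge\ \tfrac12\log2,$$
with equality if and only if $\sigma=\sigma_{\rm GEF}$. If $\gamma$ is Euler's constant, then
$$\ent(\sigma_{\rm GEF})=\tfrac12\log(2\pi e)-\gamma=0.8417\ldots$$
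\end{cor}

The earlier large deviation results for zeros that we know of are macroscopic. Besides \cite{ZZ,FZ}, they include the higher genus case \cite{Z}, non-Gaussian coefficients \cite{BZ}, the hole event \cite{GN}, and estimates of order $N^{m+1}$ for hypersurfaces \cite{SZZ}. Local limits were known for Gaussian sections \cite{BSZ} and for independent coefficients \cite{TV}, where they coincide with the Gaussian ones.

The closest precedent for Theorem \ref{MAIN} is the LDP of Lebl\'e and Serfaty \cite{LS} for empirical fields of Coulomb gases, whose rate is the sum of an entropy and a renormalized energy. We take the formulation and the scheme of the upper bound from their work. Uniqueness of the minimizer for the planar gas is not established there; for the log-gas on the line it is proved in \cite{EHL}. The lower bound in \cite{LS} is obtained by screening and gluing configurations, which controls the electric field. The last term of \eqref{F} requires control of the potential itself, so a different argument is needed.

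Our proof has two main steps. In \S\ref{FIELD} we prove an LDP for the modulus of the section. At this level gluing is linear, and we can use white noise as Donsker and Varadhan did for stationary Gaussian sequences \cite{DV}. In \S\ref{RATE} we identify the rate by a change of variables from coefficients to zeros in infinite volume. The key observation is that the zeros outside a disc of radius $R$ act on the inside through a factor $e^g$ with only $e^{O(R\log^2R)}$ essentially different values, and that multiplication by $e^g$ is triangular on Taylor coefficients. The separation into inside and outside zeros is in the spirit of Ghosh and Peres \cite{GP}.

We do not decide uniqueness for non-convex actions. For $P(x)=x^2-\mu x$, the measure \eqref{GL} is the Ginzburg--Landau model in the lowest Landau level, whose ground state energy was recently identified with that of the triangular lattice \cite{DS,AR}. Whether it freezes at finite $\mu$ is, by Theorem \ref{MAIN}, a question about the minimizers of \eqref{F}.

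\subsection{An example: the $SU(2)$ ensembles}\label{EXAMPLE}

Take the Fubini--Study metric on $\ocal(1)\to\CP^1$ and a monic $P$ of degree $k$. The action without kinetic term in \cite{FZ} is $\int P(|s|^2)\,\omega$. After the substitution $s\to N^{1/2k}s$ it has the form \eqref{GL}, with $P_N(x)=N^{-1}P(N^{1/k}x)\to x^k$. Up to a constant, the rate on ergodic processes is therefore
$$\ent(\sigma)+W(\sigma)+\tfrac1k\log\E\,e^{2kU}.$$
By $SU(2)$ invariance, $\E\,\sigma_N$ is the law of $Z_x$ for each $x$. So Theorem \ref{MIN} shows that the zeros near any fixed point converge in law, and that the limits for $k=1,2,3,\dots$ are all different. If we add the kinetic term of \cite{FZ} for the metric $\omega$, then \eqref{BK} gives $P_N(x)=2\pi x+N^{-1}P(x)$. With that normalization the kinetic term dominates, and the local LDP is the Gaussian one.

\section{Large deviations for the modulus of the section}\label{FIELD}

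In this section $m$ is arbitrary. Until \S\ref{ZEROS} we write the proofs for $r=1$. For general $r$, the modulus is the vector $(|s^1|,\dots,|s^r|)$, the action is summed over the components, and all operators act componentwise.

Let $\Omega$ be the space of nonnegative functions in $L^2_{\rm loc}(\C^m)$, with the metric
$$d(u,u')=\sum_{j\ge1}2^{-j}\min(1,\|u-u'\|_{L^2(B_j)}).$$
Let $D$ be the associated Wasserstein distance of order one on $\mcal(\Omega)$, with balls $B(Q,\delta)$. By Montel's theorem, the set $\acal=\{|f|e^{-\pi|z|^2/2}: f\text{ entire}\}$ is closed in $\Omega$. If $Q$ is stationary and carried by $\acal$, we write $\E_Q\,G(u)$ for the expectation of $G(u(0))$. Put
$$u_x=|s|\circ\Phi_x,\qquad Q_N(s)=\fint_X\delta_{u_x}\,dV(x),\qquad Q^R(u)=\fint_{B_R}\delta_{u(a+\cdot)}\,da .$$
By the {\it flat model} we mean $Q^R(|F|e^{-\pi|z|^2/2})$, where $F$ is the Gaussian entire function on $\C^m$ with covariance $e^{\pi z\cdot\bar w}$. In that model $V=\Vol(B_R)$ and $R\to\infty$.

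\subsection{Preliminaries}

Let $\Pi_N$ be the Bergman projection of $L^2(X,L^N,dV)$. Its kernel satisfies
\begin{equation}\label{BERG}
\begin{gathered}
|\Pi_N(x,y)|\le Ce^{-c\,{\rm dist}(x,y)},\\
\Pi_N(\Phi_xz,\Phi_xw)\to\Pi(z,w):=e^{\pi z\cdot\bar w-\pi(|z|^2+|w|^2)/2}.
\end{gathered}
\end{equation}
Here $L^N$ is trivialized by parallel transport from $x$, and the convergence is uniform in $x$ and locally uniform in $z,w$; see \cite{BSZ,MM1,MM2}.

In suitable holomorphic coordinates and frames at $x$ we have $u_x=|f\circ\kappa_N|e^{-\phi_N/2}$ with $f$ holomorphic, where $\kappa_N\to{\rm id}$ and $\phi_N\to\pi|z|^2$ in $C^1_{\rm loc}$, uniformly in $x$. Cauchy's estimates give
\begin{equation}\label{CAUCHY}
\sup_{B(x,1)}(|s|+|\nabla s|)\le C\|s\|_{L^2(B(x,2))}.
\end{equation}

The geodesic flow preserves Liouville measure, so
\begin{equation}\label{LIOU}
\fint_X\fint_{B_j}G(\Phi_xz)\,dz\,dV(x)=\fint_XG\,dV .
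\end{equation}
Hence, if $Q_N(s_N)$ tends to a stationary law $Q$ on $\acal$, the distribution of $|s_N|$ under $dV/V$ tends to that of $u(0)$. By \eqref{BK} and \eqref{LIOU}, $\int\|u\|^2_{H^1(B_j)}dQ_N(s)\le C_j\|s\|^2/V$. By Rellich's theorem, the fields $Q_N(s)$ with $\|s\|^2\le MV$ lie in a compact set independent of $N$. Since $\dim H^0(X,L^N)\le CV$,
\begin{equation}\label{TIGHT}
\gamma_N^0(\|s\|^2>MV)\le e^{(C-M/2)V}.
\end{equation}
Thus the laws of $Q_N$ under $\gamma_N^0$ are exponentially tight.

If $\|s_N\|^2+\|s_N'\|^2=O(V)$, then
\begin{equation}\label{MEAS}
|s_N-s_N'|\to0\text{ in measure for }dV/V\quad\Longrightarrow\quad D(Q_N(s_N),Q_N(s'_N))\to0 .
\end{equation}
Indeed, $Q_N(s_N-s_N')$ is relatively compact, its only possible limit is $\delta_0$ by \eqref{LIOU}, and its distance to $\delta_0$ bounds the distance in \eqref{MEAS}.

Finally we need grids. For fixed $\ell$ there are finite sets $\Gamma_b=\Gamma_{N,b}\subset X$, $b\in[0,1)^{2m}$, with the following properties as $N\to\infty$, uniformly in $b$.
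\begin{enumerate}
\item[(G1)] The cells $\Phi_x(K_\ell)$, $x\in\Gamma_b$, are disjoint, and $\#\Gamma_b\sim V\ell^{-2m}$.
\item[(G2)] $\Phi_x^{-1}\Phi_{\Phi_x(a)}(z)\to a+z$, uniformly for $x\in\Gamma_b$, $a\in K_\ell$ and bounded $z$.
\item[(G3)] $\ell^{2m}\int\sum_{x\in\Gamma_b}\delta_x\,db-dV$ has total variation $o(V)$.
\end{enumerate}
To construct them, use Vitali's theorem to cover all but a fraction $\epsilon$ of $X$ by finitely many disjoint closed coordinate cubes, on each of which $e$ is within $\epsilon$ of the coordinate frame. In each cube take the lattice $N^{-1/2}(1+C\epsilon)\ell(b+\Z^{2m})$. Then let $\epsilon\to0$ slowly with $N$.

\subsection{The Gaussian ensemble}

\begin{prop}\label{GAUSS}
There is a convex good rate function $I$ on $\mcal(\Omega)$, independent of $(X,L,h)$, such that
\begin{equation}\label{BALLS}
-I(Q)=\lim_{\delta\to0}\limsup_{N\to\infty}\frac1V\log\gamma_N^0\big(Q_N\in B(Q,\delta)\big).
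\end{equation}
The same holds with $\liminf$, and in the flat model. If $I(Q)<\infty$, then $Q$ is stationary, $Q(\acal)=1$ and $\E_Qu^2<\infty$.
\end{prop}

\begin{proof}
Write $s=\Pi_N\xi$, where $\xi$ is complex white noise on $L^2(X,L^N)$. Fix $\ell$, and put $K=K_\ell$ and $\Gamma=\Gamma_0$. For $x\in\Gamma$, let $J_x:L^2(X,L^N)\to L^2(K)$ be the pullback by $\Phi_x$ multiplied by the square root of the Jacobian. By (G1), the $J_x\xi$ are independent white noises on $K$. So the functions $\psi_x=\Pi J_x\xi$ are independent, with a common law that depends only on $\ell$. Put
$$Q_{N,\ell}=\frac1{\#\Gamma}\sum_{x\in\Gamma}\fint_K\delta_{|\psi_x(a+\cdot)|}\,da .$$
This is a continuous affine image of the empirical measure of the $|\psi_x|$. By Sanov's theorem it satisfies an LDP with speed $V$ and a convex rate $I^{(\ell)}$ independent of $X$.

Let $K'$ and $K''$ consist of the points of $K$ at distance more than $\sqrt\ell$ and $2\sqrt\ell$ from $\partial K$, respectively. Consider the error operator
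$$\mathsf E\xi=\big(1_{K'}(J_x\Pi_N\xi-\Pi J_x\xi)\big)_{x\in\Gamma}.$$
By \eqref{BERG}, its kernel is uniformly $o(1)$ when both variables lie in one cell. Otherwise they are at distance at least $\sqrt\ell/2$, and the exponential bound applies. Schur's test and direct integration give, for large $N$,
$$\|\mathsf E\|\le\eta_\ell,\qquad\|\mathsf E\|_{HS}^2\le\eta_\ell^2V,\qquad\text{where }\eta_\ell\to0\text{ as }\ell\to\infty .$$
Diagonalizing $\mathsf E^*\mathsf E$, we get $\E\exp(\|\mathsf E\xi\|^2/2\eta_\ell^2)\le e^V$.

To compare $Q_N(s)$ with $Q_{N,\ell}$, pair $u_{\Phi_x(a)}$ with $|\psi_x(a+\cdot)|$ for $a\in K''$. The remaining centers, and the terms $j>\sqrt\ell$ in the metric $d$, contribute $O(\ell^{-1/2})+o(1)$. In the other terms $a+B_j\subset K'$. There (G2) and \eqref{CAUCHY} allow us to replace $u_{\Phi_x(a)}$ by $|J_xs(a+\cdot)|$, at a total cost $o(1)\|s\|/\sqrt V$. By Cauchy--Schwarz,
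$$D(Q_N(s),Q_{N,\ell})\le C\ell^{-1/2}+C\frac{\|\mathsf E\xi\|}{\sqrt V}+o(1)\Big(1+\frac{\|s\|}{\sqrt V}\Big),$$
with $C$ independent of $\ell$. Together with \eqref{TIGHT}, this yields for every $\delta>0$
$$\lim_{\ell\to\infty}\limsup_{N\to\infty}\frac1V\log\PP\big(D(Q_N,Q_{N,\ell})\ge\delta\big)=-\infty .$$
It follows that the $\limsup$ in \eqref{BALLS} is at most $-\limsup_\ell\inf_{B(Q,3\delta)}I^{(\ell)}$, while the $\liminf$ is at least $-\liminf_\ell\inf_{B(Q,\delta/2)}I^{(\ell)}$. So both versions of \eqref{BALLS} hold with
\begin{equation}\label{IDEF}
I(Q)=\lim_{\delta\to0}\limsup_{\ell\to\infty}\inf_{B(Q,\delta)}I^{(\ell)} .
\end{equation}
This function is convex. By exponential tightness and \cite[Theorem 4.1.11, Lemma 1.2.18]{DZ}, it is good and the full LDP holds.

The proof of \eqref{BALLS} applies to the flat model, with $\Pi_N=\Pi$ and the lattice cubes contained in $B_R$. There the empirical field is carried by $\acal$ and is asymptotically translation invariant. So any $Q$ of finite rate is stationary and carried by $\acal$. The moment bound follows from \eqref{TIGHT} and Fatou's lemma.
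\end{proof}

By the ergodic theorem, $I$ vanishes at the law of $|F|e^{-\pi|z|^2/2}$.

\subsection{Adding the interaction}

Put $I_P(Q)=I(Q)+\E_Q[P(u^2)-u^2]$, with $I_P=\infty$ where $I=\infty$.

\begin{prop}\label{TILT}
Under $\gamma_N$, the field $Q_N$ satisfies an LDP with speed $V$ and good rate $I_P-\min I_P$. Moreover $V^{-1}\log\Xi_N\to-\min I_P$.
\end{prop}

\begin{proof}
The measure $e^{-S}ds$ has density at most $e^{CV}$ with respect to $\gamma_N^0$, so exponential tightness persists. It therefore suffices to prove both versions of \eqref{BALLS} for $e^{-S}ds$ and $I_P$. The upper bound follows from Proposition \ref{GAUSS}, \eqref{HYP} and Fatou's lemma. For the lower bound we must remove high peaks of $s$, which affect the action but not the limit of $Q_N(s)$.

Let $I_P(Q)<\infty$, let $k=\deg P$, and let $k'$ bound the degrees of the $P_N$. Then $\E_Qu^{2k}<\infty$. For a large $M$ and some $\delta_N\to0$, the set
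$$A_N=\{s:Q_N(s)\in B(Q,\delta_N),\ \|s\|^2\le MV\}$$
has Gaussian measure at least $e^{-VI(Q)-o(V)}$. Let $M_N\to\infty$ so slowly that $M_N^{2k'}(P_N-P)\to0$ coefficientwise, and that
\begin{equation}\label{UI}
\fint_X\min(|s|,M_N)^{2k}dV\to\E_Qu^{2k}\quad\text{uniformly on }A_N .
\end{equation}
Partition $X$ into $O(V)$ pieces of diameter at most one, and let $O(s)$ be the union of those on which $\sup|s|>M_N$. By \eqref{CAUCHY} there are $o(V)$ such pieces, so $O(s)$ takes $e^{o(V)}$ values on $A_N$. We may thus assume that $O(s)=O$ is constant on $A_N$.

Let $T=\Pi_N1_{X\setminus O}\Pi_N$, so that $0\le T\le1$ on $H^0(X,L^N)$. If $s$ and $\tilde s$ are independent with law $\gamma_N^0$, then
$$s'=Ts+G,\qquad G=(1-T^2)^{1/2}\tilde s,$$
again has law $\gamma_N^0$. The Gaussian section $G$ satisfies $\E|G(x)|^2\le C$ and $\E\|G\|^2\le2\tr(1-T)=o(V)$. Hence $\fint|G|^{2k'}=o(1)$ on an event of probability at least $\frac12$, independent of $s$. We work on this event, with $s\in A_N$.

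First, $s-Ts=\Pi_N(1_Os)$ has $L^1$ norm at most $C\Vol(O)^{1/2}\|s\|=o(V)$. By \eqref{MEAS}, $Q_N(s')\to Q$. Second,
$$|Ts(x)|\le\int_X|\Pi_N(x,y)|\min(|s(y)|,M_N)\,dV(y)\le CM_N .$$
The functions $\min(|s|,M_N)^{2k}$ converge in distribution, and their means converge by \eqref{UI}, so they are uniformly integrable. The kernel $|\Pi_N|$ is bounded on $L^\infty$ and on $L^{2k}$, so $|Ts|^{2k}$ and $|s'|^{2k}$ are uniformly integrable too. By the choice of $M_N$,
$$\fint_X\big(P_N(|s'|^2)-|s'|^2\big)dV\to\E_Q[P(u^2)-u^2].$$
Both limits hold uniformly on an event of probability at least $\frac12\gamma_N^0(A_N)$. Since $s'$ has law $\gamma_N^0$, the lower bound follows.
\end{proof}

\subsection{Proof of Theorem \ref{HIGHER}}\label{ZEROS}

Now let $u=(|f^i|e^{-\pi|z|^2/2})_{i\le r}$ and $f=(f^1,\dots,f^r)$.

\begin{lem}\label{TRANS}
If $I(Q)<\infty$, then $0$ is a regular value of $f$ for $Q$-almost every $u$.
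\end{lem}

\begin{proof}
Let $j(a)$ be the $1$-jet at $z=0$ of $f(a+z)e^{-\pi z\cdot\bar a-\pi|a|^2/2}$. The jets of singular zeros form an algebraic set $\Sigma$ of complex codimension $r+(m-r+1)=m+1$. It is invariant under changes of the phases of the $f^i$.

Suppose the lemma fails. By stationarity there are $M,\alpha>0$ such that, for every $\eta>0$, the relatively open set
$$\{u\in\acal^r:\ \|u\|_{L^2(B_3)}<M,\ {\rm dist}(j(a),\Sigma)<\eta\text{ for some }a\in B_1\}$$
has $Q$-measure greater than $\alpha$. In the flat model, the same holds for $Q^R$ when it is close enough to $Q$. Fix $\ell$ so large that the Gaussian jets at any $\ell$-separated points have joint covariance at least $\frac12$. For small $\eta$, Cauchy's estimates then give $n=\lceil cV\rceil$ points of $\eta\Z^{2m}\cap B_{R+2}$, which are $\ell$-separated and at which $|j(a)|\le C$ and ${\rm dist}(j(a),\Sigma)\le C\eta$. The constants do not depend on $\eta$.

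There are at most $(C\eta^{-2m})^n$ such sets of points. For each, the conditions on the jets have probability at most $(C\eta^{2m+2})^n$. By \eqref{BALLS}, $I(Q)\ge-c\log(C\eta^2)$ for all small $\eta$, a contradiction.
\end{proof}

Let $\dcal(u)\in\xcal$ be the volume measure of $\{f=0\}$. If $u_{x_N}\to u$ in $\Omega$, then by Montel's theorem the local holomorphic representatives converge to $f$, up to phases. If $0$ is a regular value of $f$, the implicit function theorem gives $Z_{x_N}\to\dcal(u)$. By Lemma \ref{TRANS} and the extended continuous mapping theorem, along any subsequence,
\begin{equation}\label{CONT}
Q_N(s_N)\to Q,\quad I(Q)<\infty\quad\Longrightarrow\quad\sigma_N(s_N)\to\dcal_*Q .
\end{equation}
For the same reason $\dcal_*$ is continuous on $\{I<\infty\}$, so
\begin{equation}\label{CONTR}
\sigma\longmapsto\inf\{I_P(Q):\dcal_*Q=\sigma\}-\min I_P
\end{equation}
is a good rate function.

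If an open set contains $\dcal_*Q$ and $I_P(Q)<\infty$, then by \eqref{CONT} it contains $\sigma_N(s)$ whenever $N$ is large and $Q_N(s)$ is near $Q$. Proposition \ref{TILT} gives the lower bound. For a closed set $E$, let $E_n$ be the closure of $\{Q_N(s):N\ge n,\ \sigma_N(s)\in E\}$. Since $I_P$ has compact sublevel sets, $\inf_{E_n}I_P\uparrow\inf_{\cap E_n}I_P$. By \eqref{CONT}, $\dcal_*$ maps every point of finite rate in $\bigcap E_n$ into $E$. This gives the upper bound and proves Theorem \ref{HIGHER}. \qed

\section{Proof of Theorem \ref{MAIN}}\label{RATE}

From now on $m=r=1$. Put $\Psi(u)=u^2-\log u^2-1\ge0$. Let $Q$ be a stationary law on $\acal$ with $\E_Q\Psi(u)<\infty$. Then $\log u$ is integrable and $\Delta\log u=2\pi(Z-dz)$, with zeros counted with multiplicity. So the zero process $\sigma=\dcal_*Q$ and its ergodic components have intensity one. We define
$$J(Q)=\ent(\sigma)+W(\sigma)+\E_Q\Psi(u)-\tfrac12\log2 ,$$
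and $J=\infty$ on all other laws. The main step is the following identity.

\begin{prop}\label{KEY}
$I=J$.
\end{prop}

Since $I$ does not depend on the model, we may prove $I\ge J$ on the round sphere and $I\le J$ in the flat model.

Both proofs use the same formula for the energy. Let $\mu$ be the sum of $n$ distinct unit point masses minus a uniform measure of mass $n$ on a sphere or a disc. Put $\|\mu\|_t^2=\iint e^{-t|x-y|^2}d\mu\,d\mu\ge0$. From $-\log|x|=\frac12\int_0^\infty(e^{-t|x|^2}-e^{-t})\frac{dt}t$ we get
\begin{equation}\label{H}
H(\mu):=-\iint_{x\ne y}\log|x-y|\,d\mu\,d\mu=\frac12\int_0^\infty\big(\|\mu\|_t^2-n(1-e^{-t})\big)\frac{dt}t .
\end{equation}

\subsection{The inequality $I\ge J$}

Realize $(\CP^1,N\omega_{FS})$ as the round sphere of area $N$ in $\R^3$, and put $d\nu=dV/N$. Write $H_N(\zeta)=H(\sum\delta_{\zeta_j}-dV)$ and $y=\int\log|s|\,d\nu$. We need the joint probability current of \cite{FH,ZZ} with its constant to order $N$.

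\begin{lem}\label{JPC}
Under $\gamma_N^0$, the law of $(y,\zeta_1,\dots,\zeta_N)$ is
$$2^{N/2}e^{O(\log N)}\exp\Big(2y-\int\Psi(|s|)\,dV-H_N(\zeta)\Big)\,dy\,d\nu^{\otimes N}(\zeta).$$
\end{lem}

\begin{proof}
The monomials $(\frac{N+1}N\binom Nj)^{1/2}z^j$ are orthonormal. The map from $(c,\zeta)$ to the coefficients of $c\prod(z-\zeta_j)$ has degree $N!$ and real Jacobian $|c|^{2N}|\Delta(\zeta)|^2$, where $\Delta$ is the Vandermonde determinant.

Let $[z,w]=|z-w|(1+|z|^2)^{-1/2}(1+|w|^2)^{-1/2}$. The distance in $\R^3$ is $\sqrt{N/\pi}\,[z,w]$, and $\int\log[z,w]\,d\nu(w)=-\frac12$. Therefore
\begin{gather*}
|c|\prod(1+|\zeta_j|^2)^{1/2}=e^{y+N/2},\\
\sum_{i\ne j}\log[\zeta_i,\zeta_j]=-H_N-\frac{N^2}2+\frac N2\log\frac N\pi .
\end{gather*}
After integrating out the phase of $c$, the density is, up to a bounded constant,
$$\frac{e^{(N+1)(2y+N)}}{N!\prod_j\binom Nj}\,e^{-\|s\|^2}\prod_{i\ne j}[\zeta_i,\zeta_j].$$
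Stirling's formula gives $\log\big(N!\prod_j\binom Nj\big)=\frac{N^2}2+\frac N2\log(2\pi N)+O(\log N)$. It remains to use $\int\Psi(|s|)dV=\|s\|^2-2Ny-N$.
\end{proof}

\begin{lem}\label{LSC}
We have $H_N\ge-CN$. If $\sigma$ is a stationary point process of intensity one, then:

{\rm (i)} $\sigma_N\to\sigma$ implies $\liminf H_N/N\ge W(\sigma)$;

{\rm (ii)} for each $a<\ent(\sigma)$ there is a neighborhood $\ocal$ of $\sigma$ with $\nu^{\otimes N}(\sigma_N\in\ocal)\le e^{-aN}$ for large $N$.
\end{lem}

\begin{proof}
A spherical cap of chordal radius $\rho$ has area $\pi\rho^2$. So for $\mu=\sum\delta_{\zeta_j}-dV$,
$$\frac1N\|\mu\|_t^2=\frac1N\sum_{i,j}e^{-t|\zeta_i-\zeta_j|^2}-\frac\pi t(1-e^{-tN/\pi})\ge\max\Big(0,1-\frac\pi t\Big).$$
The bracket in \eqref{H} is thus at least $-N\min(t,\pi/t)$, and $H_N\ge-CN$.

Let $\chi,\chi'$ be nonnegative radial functions in $C_c(\C)$, with $\int\chi=1$ and $\chi'\le e^{-t|z|^2}$. The normalized double sum is at least
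$$(1-o(1))\int\sum_{\zeta,\zeta'\in Z}\chi(\zeta)\chi'(\zeta-\zeta')\,d\sigma_N(Z).$$
The integrand is continuous and nonnegative. Hence $\liminf\|\mu\|_t^2/N\ge v_\sigma(t)$, and (i) follows from Fatou's lemma.

For (ii), replace $\nu^{\otimes N}$ by the Poisson process of intensity $dV$, at the cost of a factor $C\sqrt N$. By the variational formula for relative entropy, there are $\ell$ and a bounded continuous function $G$ of $Z|_{K_\ell}$ with $\int e^Gd\Poi=1$ and $\int G\,d\sigma>a\ell^2$. By (G3), Jensen's inequality and the independence of the cells,
$$\E\exp\Big(\frac N{\ell^2}\int G\,d\sigma_N\Big)\le e^{o(N)}\int\prod_{x\in\Gamma_b}\E\,e^{G(Z_x)}\,db=e^{o(N)} .$$
Chebyshev's inequality gives (ii).
\end{proof}

Suppose now that $I(Q)<\infty$, and fix $\epsilon>0$. By Jensen's inequality $\int\Psi(|s|)dV\ge N\Psi(e^y)$, and $\int e^{2y-\epsilon N\Psi(e^y)}dy$ is bounded in $N$. By Lemma \ref{JPC}, the set $A=\{s:Q_N(s)\in B(Q,\delta)\}$ satisfies
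$$\gamma_N^0(A)\le2^{N/2}e^{o(N)}\,\nu^{\otimes N}(A^\flat)\,\sup_A\exp\Big(-(1-\epsilon)\int\Psi(|s|)dV-H_N\Big),$$
where $A^\flat$ is the set of zero configurations of elements of $A$. Let $N\to\infty$ and then $\delta\to0$. Fatou's lemma and $H_N\ge-CN$ show first that $\E_Q\Psi(u)<\infty$. Then \eqref{CONT} and Lemma \ref{LSC} give $I(Q)\ge J(Q)-\epsilon\,\E_Q\Psi(u)$. Hence $I\ge J$.

\subsection{The energy of a truncated process}

Put $B=B_R$ and $V=\pi R^2$. For a configuration $Z$, let $n=Z(B)$, let $\mu=1_B(Z-\frac nV\,dz)$, and write $H^R=H(\mu)$. The bracket in \eqref{H} is at least $-\min(nt,2\pi n^2/(Vt))$, so
\begin{equation}\label{HLOW}
H^R\ge-C(n+n^2/V).
\end{equation}
The next lemma shows that a sharp cutoff costs no energy at order $V$.

\begin{lem}\label{TRUNC}
Let $\sigma$ be stationary of intensity one, with $W(\sigma)<\infty$. Then ${\rm Var}(n)=o(V)$ and $\limsup\E H^R/V\le W(\sigma)$.
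\end{lem}

\begin{proof}
Second moments are locally finite, so $\sigma$ has a spectral measure $\Lambda$. It is translation bounded, and ${\rm Var}\int G\,dZ=\int|\hat G|^2d\Lambda$; see \cite[\S8.2]{DVJ}. We have $v_\sigma(t)=\int g_t\,d\Lambda$, where $g_t(k)=\frac\pi te^{-\pi^2|k|^2/t}$. The finiteness of $\int_0^1v_\sigma(t)\frac{dt}t$ therefore gives
$$\int|k|^{-2}(1+|k|)^{-1}d\Lambda(k)<\infty .$$
Let $p_\tau(k)=\frac\tau{2\pi}(\tau^2+|k|^2)^{-3/2}$ be the Poisson kernel, and put $b(\tau)=\int p_\tau d\Lambda$. By Tonelli's theorem and dominated convergence,
\begin{equation}\label{DINI}
\int_0^1b(\tau)\frac{d\tau}\tau<\infty,\qquad\lim_{\tau\to0}b(\tau)=0 .
\end{equation}
The decay of Bessel functions gives $|\hat1_B|^2+R^{-2}|\nabla\hat1_B|^2\le CVp_{1/R}$. In particular ${\rm Var}(n)\le CVb(1/R)=o(V)$. Moreover $\|\mu\|_t^2=\int g_t|\hat\mu|^2$, and
\begin{equation}\label{MUHAT}
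\E|\hat\mu(\xi)|^2=\int\big|\hat1_B(k+\xi)-V^{-1}\hat1_B(\xi)\hat1_B(k)\big|^2d\Lambda(k).
\end{equation}
Fix a small $t_0>0$. We split \eqref{H} into three ranges.

Let $t\le R^{-2}$. In \eqref{MUHAT} use $p_{1/R}(k+\xi)\le C(1+R|\xi|)^3p_{1/R}(k)$, and also the gradient bound when $|\xi|\le1/R$. This gives $\E|\hat\mu(\xi)|^2\le CV(R^2|\xi|^2+R^3|\xi|^3)b(1/R)$. Hence $\E\|\mu\|_t^2\le CVtR^2b(1/R)$.

Let $R^{-2}\le t\le t_0$. We bound the two terms of \eqref{MUHAT} separately. Since $g_t\le Cp_{\sqrt t}$ and $p_{\sqrt t}*p_{1/R}=p_{\sqrt t+1/R}\le2p_{\sqrt t}$,
$$\E\|\mu\|_t^2\le CV\Big(b(\sqrt t)+\frac{b(1/R)}{tR^2}\Big).$$

Let $t\ge t_0$. The point--point part of $\|\mu\|_t^2$ has mean at most $V(v_\sigma(t)+\pi/t)$. Since $n/V\to1$ in $L^2$, replacing $n/V$ by $1$ in the other parts changes their mean by $o(V)/t$. After this replacement their total mean is
$$-\iint_{B\times B}e^{-t|z-w|^2}dz\,dw=-V\frac\pi t(1-o(1)),$$
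uniformly in $t\ge t_0$. Thus $\E\|\mu\|_t^2\le V(v_\sigma(t)+o(1)/t)$.

Insert the three bounds and $\E n=V$ in \eqref{H}. Let $R\to\infty$ and then $t_0\to0$, using \eqref{DINI}.
\end{proof}

\subsection{The inequality $I\le J$}

The functional $J$ is the average of its values on ergodic components. For the entropy this is \cite[Theorem 15.20]{G}, applied to the configurations in unit squares. For the other terms it is Tonelli's theorem. Since $I$ is convex and lower semi-continuous, it is at most the average of its values on the components. We may therefore assume that $Q$ is ergodic and $J(Q)<\infty$. We have to show that
\begin{equation}\label{GOAL}
\PP\big(Q^R(|F|e^{-\pi|z|^2/2})\in B(Q,\delta)\big)\ge e^{-VJ(Q)-o(V)}\quad\text{for every }\delta>0 .
\end{equation}

Let $u=|f|e^{-\pi|z|^2/2}$ have law $Q$, and let $\zeta_1,\dots,\zeta_n$ be the zeros of $f$ in $B$. By the ergodic theorem and Lemma \ref{TRUNC}, there is a Borel set of {\it typical} $u$, of probability tending to one, on which the following hold uniformly:
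\begin{gather*}
|n-V|\le R,\qquad\sum|\zeta_j|^2/R^2=V/2+o(V),\qquad Q^R(u)\to Q,\\
y:=\fint_B\log u\to\E_Q\log u,\qquad\fint_B|\log u|\le C,\qquad\fint_Bu^2\to\E_Qu^2 .
\end{gather*}
The images of Borel sets that occur below are analytic, hence measurable.

\medskip\noindent{\it Step 1: the outside zeros.}
On $B$ write $f=p_\zeta e^g$, where $p_\zeta=\prod(z-\zeta_j)$ and the phase of $f$ is chosen to make $g(0)$ real. For typical $u$, the harmonic function $\Re g=\log u+\pi|z|^2/2-\log|p_\zeta|$ has norm $O(R^5)$ in $L^1(B)$. Interior estimates give $|g|\le CR^6$ on $B_{R-1/2}$. So the Taylor coefficients of $g$ satisfy
$$|g_j|(R-1)^j\le CR^6e^{-j/2R}.$$
Drop those with $j>20R\log R$, and round the other numbers $g_j(R-1)^j$ to $R^{-3}\Z[i]$. We obtain a polynomial $\tilde g$ with
\begin{equation}\label{NET}
|g-\tilde g|\le1/R\quad\text{on }B_{R-1}.
\end{equation}
The pair $(n,\tilde g)$ takes only $e^{O(R\log^2R)}=e^{o(V)}$ values. Let $E(n,\tilde g)\subset B^n$ be the symmetric set of configurations $\zeta$ of those typical $u$ that give the pair $(n,\tilde g)$.

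\medskip\noindent{\it Step 2: from zeros to coefficients.}
For $\zeta\in E(n,\tilde g)$ and $|c-1|\le1/V$, expand in the basis \eqref{GEF}:
$$\tilde f=c\,p_\zeta\,e^{\tilde g}=\sum_{j\ge0}a_je_j .$$
Let $\bcal(n,\tilde g)\subset\C^{n+1}$ be the set of all resulting vectors $(a_0,\dots,a_n)$. Multiplication by $e^{\tilde g}$ modulo $z^{n+1}$ is a triangular linear map with diagonal entries $e^{\tilde g(0)}$. Therefore
\begin{equation}\label{VOL}
\Vol\bcal(n,\tilde g)=C_n\,|e^{\tilde g(0)}|^{2(n+1)}\int_{|c-1|\le1/V}|c|^{2n}d^2c\int_{E(n,\tilde g)}|\Delta(\zeta)|^2d\zeta,
\end{equation}
where $C_n=\frac1{n!}\prod_{j=0}^nj!\,\pi^{-j}$. By Stirling's formula,
$$\log C_n=\frac{n^2}2\log\frac n\pi-\frac34n^2+\frac n2\log2+O(\log n).$$
The integral in $c$ is $e^{o(V)}$. By \eqref{NET}, replacing $\tilde g(0)$ by $g(0)$ also costs only $e^{o(V)}$.

Put $w(\zeta)=\fint_B\log|z-\zeta|\,dz=\log R-\frac12+|\zeta|^2/2R^2$. The mean value property of $\Re g$ and the definition of $H^R$ give
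\begin{gather*}
g(0)=y+\frac V4-\sum w(\zeta_j),\\
H^R=-\log|\Delta|^2+2n\sum w(\zeta_j)-n^2\Big(\log R-\frac14\Big).
\end{gather*}
Combining these formulas,
\begin{align*}
\log C_n+2ng(0)+\log|\Delta|^2&=2ny-H^R+\frac n2\log2\\
&\qquad+\frac{n^2}2\Big(\frac Vn-1-\log\frac Vn\Big)+O(\log n),\\
2g(0)&=V-n\log(V/\pi)+o(V).
\end{align*}
The term with the factor $n^2$ is nonnegative. So \eqref{VOL} yields
\begin{equation}\label{VOL2}
\pi^{-n}\Vol\bcal(n,\tilde g)\ge e^{V(\E_Q\log u^2+1+\frac12\log2)-o(V)}\;V^{-n}\int_{E(n,\tilde g)}e^{-H^R}d\zeta .
\end{equation}

\medskip\noindent{\it Step 3: entropy.}
Let $E$ be the union of the sets $E(n,\tilde g)$, viewed as a set of configurations in $B$. Then $\sigma(E)\to1$. Let $\rho$ be the density of $\sigma$ with respect to $\Poi$ on $B$. Since $V^{-n}\ge e^{-V}/n!$, Jensen's inequality gives
\begin{align*}
\sum_{n,\tilde g}V^{-n}\int_{E(n,\tilde g)}e^{-H^R}d\zeta&\ge\int_Ee^{-H^R}d\Poi\\
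&\ge\sigma(E)\exp\Big(-\frac1{\sigma(E)}\int_E(H^R+\log\rho)\,d\sigma\Big).
\end{align*}
By \eqref{HLOW}, the negative part of $H^R/V$ is uniformly integrable. So Lemma \ref{TRUNC} gives $\int_EH^Rd\sigma\le VW(\sigma)+o(V)$. Also
$$\int_E\log\rho\,d\sigma\le\Ent_B(\sigma)+1\le V\ent(\sigma)+o(V).$$
The last inequality follows from the superadditivity of $\Ent$, on packing $K_{2R}\setminus B$ with squares of large fixed side. There are $e^{o(V)}$ pairs $(n,\tilde g)$, so by \eqref{VOL2} one of them satisfies
\begin{equation}\label{VOL3}
\pi^{-n}\Vol\bcal(n,\tilde g)\ge e^{V(\E_Qu^2-J(Q))-o(V)} .
\end{equation}
We fix this pair.

\medskip\noindent{\it Step 4: the Gaussian weight.}
Each $\tilde f$ in Step 2 satisfies $\tilde f=(1+O(1/R))f$ on $B_{R-1}$ for some typical $f$. Put
$$\lambda_j(\tau)=\int_{B_\tau}|e_j|^2e^{-\pi|z|^2}dz=\frac1{j!}\int_0^{\pi\tau^2}x^je^{-x}dx,\qquad\lambda_j=\lambda_j(R-1).$$
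The $e_j$ are orthogonal on every centered disc, so
\begin{equation}\label{NORM}
\sum_{j\ge0}\lambda_j|a_j|^2\le V\,\E_Qu^2+o(V).
\end{equation}
Let $n'=\lfloor V-R^{3/2}\rfloor$. By the central limit theorem, $\lambda_j\to1$ uniformly for $j\le n'$, and $\lambda_j\ge c>0$ for $j\le n$. Let $\bcal'$ be the projection of $\bcal(n,\tilde g)$ to the coordinates $j\le n'$. By \eqref{NORM}, the fibers have volume at most $(CV)^{n-n'}=e^{o(V)}$, and $\sum_{j\le n'}|a_j|^2\le V\E_Qu^2+o(V)$ on $\bcal'$. Hence, by \eqref{VOL3}, the event
$$(\xi_0,\dots,\xi_{n'})\in\bcal',\qquad|\xi_j|\le j\quad\text{for all }j>n'$$
has probability at least $e^{-VJ(Q)-o(V)}$.

On this event, $F$ and some $\tilde f$ have the same coefficients for $j\le n'$. Fix $\theta<1$. A linear substitution in the integral defining $\lambda_j$ shows that, for large $R$ and $j>n'$,
$$\lambda_j\big(\sqrt\theta\,(R-1)\big)\le\theta^{j}e^{(1-\theta)V}\lambda_j\le e^{-c_\theta j}\lambda_j .$$
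With \eqref{NORM}, this shows that $(F-\tilde f)e^{-\pi|z|^2/2}$ has norm $o(1)$ in $L^2(B_{\sqrt\theta(R-1)})$. So the empirical field of $F$ is within $1-\theta+o(1)$ of $Q^R(u)$ for a typical $u$, and hence of $Q$. Taking $\theta$ close to one proves \eqref{GOAL}, and with it Proposition \ref{KEY}. \qed

\subsection{Completion of the proof of Theorem \ref{MAIN}}\label{COMPLETE}

By Proposition \ref{KEY},
\begin{equation}\label{IP}
I_P(Q)=\ent(\sigma)+W(\sigma)+\E_Q[P(u^2)-\log u^2]-1-\tfrac12\log2,\qquad\sigma=\dcal_*Q .
\end{equation}
Let $Q$ be ergodic with $I_P(Q)<\infty$. By Jensen's formula, the integral in \eqref{U} equals $\log u(0)-\fint_{B_R}\log u$. So $\log u(0)-\E_Q\log u$ is a function of $Z$, and it is the potential of $\sigma$. Thus $u^2=\lambda e^{2U}$ for a constant $\lambda$.

Conversely, suppose that an ergodic $\sigma$ has a potential. By Weierstrass's theorem, $U(Z-z)+\pi|z|^2/2=\log|f(z)|$ for an entire $f$. Hence $\sqrt\lambda\,e^U$ defines an ergodic law on $\acal$ for every $\lambda>0$, and the expectation in \eqref{IP} equals $\E P(\lambda e^{2U})-\log\lambda$.

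For general $Q$, the value \eqref{IP} is the average over ergodic components, and $\dcal_*$ maps these to the ergodic components of $\sigma$. On each component of finite free energy we may choose the smallest minimizing $\lambda$, which is a measurable choice. It follows that
$$\inf\{I_P(Q):\dcal_*Q=\sigma\}=\fcal_P(\sigma)-1-\tfrac12\log2 .$$
Theorem \ref{MAIN} now follows from \eqref{CONTR} and Proposition \ref{TILT}. \qed

\section{Minimizers of the free energy}

The functionals depend only on $P$, so in studying their minimizers we may take $P_N=P$ on the round sphere.

\subsection{Proof of Theorem \ref{MIN}(a)}

We use the Pr\'ekopa--Leindler inequality to obtain concentration, following Maurey \cite{M}. A nonconstant convex even polynomial is strictly convex, and increasing on $[0,\infty)$. So $w\mapsto P(|w|^2)$ is strictly convex on $\C$.

Suppose that $Q\ne Q'$ both minimize $I_P$, and let $\delta=D(Q,Q')/3$. Let $A$ and $A'$ be the sets of $s$ with $\|s\|^2\le MV$ whose field lies in $B(Q,\delta)$ and $B(Q',\delta)$, respectively. For large $M$, both have $\gamma_N$-measure $e^{-o(N)}$. By \eqref{MEAS} there is $\eta>0$ such that, for large $N$ and all $s\in A$, $s'\in A'$, we have $|s-s'|>\eta$ on a set of area $\eta N$. On half of that set, $|s|$ and $|s'|$ are bounded by a constant. Strict convexity gives
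$$\tfrac12S(s)+\tfrac12S(s')\ge S\big(\tfrac12(s+s')\big)+cN .$$
By the Pr\'ekopa--Leindler inequality, $\gamma_N(A)\gamma_N(A')\le e^{-2cN}$, a contradiction.

Thus $I_P$ has a unique minimizer, and so does $\fcal_P$. Almost every ergodic component of a minimizer is a minimizer, so $\sigma_P$ is ergodic. The remaining assertions follow from Theorem \ref{MAIN} and the Borel--Cantelli lemma. \qed

\subsection{Proof of Theorem \ref{MIN}(b)}

We show that $\lim N^{-1}\log\Xi_N$ is strictly convex in $P$, in analogy with the theorem of Griffiths and Ruelle for lattice systems \cite{GR}.

\begin{lem}\label{VAR}
Let $\dot P=P_1-P_0\ne0$, $P_\tau=P_0+\tau\dot P$ and $\dot S=\int\dot P(|s|^2)dV$. In the ensemble with potential $P_\tau$ we have ${\rm Var}(\dot S)\ge cN$, uniformly for $\frac14\le\tau\le\frac34$ and large $N$.
\end{lem}

\begin{proof}
Let $k=\deg P_\tau=\max(\deg P_0,\deg P_1)$. Integration by parts gives $\E\int|s|^2P_\tau'(|s|^2)dV=N+1$. By homogeneity, $\E|s(x)|^{2k}\le C$ for every $x$. Put $G=\Pi_N(\dot P'(|s|^2)s)$, so that $d\dot S(Y)=2\Re\langle G,Y\rangle$. Put $\varrho(t)=t^2(1+t^2)^{-1/2}$. We claim that
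\begin{equation}\label{GRAD}
\E\,\varrho(|G(x)|)\ge c>0 .
\end{equation}

Let $\kappa$ be the multiple of $\Pi_N(\cdot,x)$ of unit norm, and decompose orthogonally $s=s^\perp+w\kappa$. Define polynomials in $w,\bar w$ by
$$q(w)=S(s^\perp+w\kappa)-S(s^\perp),\qquad\dot q(w)=\dot S(s^\perp+w\kappa)-\dot S(s^\perp).$$
Given $s^\perp$, the density of $w$ is proportional to $e^{-q}$. Since $\Pi_N(x,x)\ge1$, we have $|G(x)|\ge|\partial_{\bar w}\dot q|$. The leading homogeneous parts of $q$ and $\dot q$ are deterministic multiples of $|w|^{2k}$ and $|w|^{2\deg\dot P}$. Their coefficients stay away from zero, because $\int|\kappa|^{2j}dV\to1/j$. All coefficients are bounded by $C\int(1+|s^\perp|^{2k-1})|\kappa|\,dV$, which has bounded mean. So with probability at least $\frac12$, the pair $(q,\dot q)$ lies in a fixed compact set of such pairs. On that set $\int\varrho(|\partial_{\bar w}\dot q|)e^{-q}/\int e^{-q}$ is continuous and positive. This proves \eqref{GRAD}.

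Let $\chi:\R\to[0,1]$ be smooth, compactly supported, and equal to one on $[0,M^2]$, where $M\ge1$. Define a vector field on $H^0(X,L^N)$ by
$$Y(s)=\Pi_N\big(G_M(1+|G_M|^2)^{-1/2}\big),\qquad G_M=\Pi_N\big((\chi\dot P')(|s|^2)s\big).$$
By \eqref{BERG}, $|Y|\le C$ pointwise and $\E\|G-G_M\|_{L^1}\le CN/M$. The differential $DY$ has operator norm at most $C_M$. Since $\varrho$ is $2$-Lipschitz, for a large fixed $M$,
$$\tfrac12\,\E\,d\dot S(Y)\ge\E\int\varrho(|G|)\,dV-3\,\E\|G-G_M\|_{L^1}\ge cN .$$
Put $\Theta=dS(Y)-\operatorname{div}Y$. Integration by parts gives $\E\,\Theta=0$, $\E(\dot S\Theta)=\E\,d\dot S(Y)$ and
$$\E\,\Theta^2=\E\big[\tr(DY\circ DY)+\operatorname{Hess}S(Y,Y)\big]\le CN .$$
The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

Now let $\sigma$ minimize both $\fcal_{P_0}$ and $\fcal_{P_1}$. Passing to a component, we may assume that it is ergodic. There is nothing to prove if both polynomials are linear, so suppose $\deg P_1\ge2$. Let $\lambda_0,\lambda_1$ be optimal in \eqref{F}. Replace $P_1(x)$ by $P_1(\lambda_1x/\lambda_0)$. This changes $\fcal_{P_1}$ by a constant and makes $\lambda_0$ optimal for both polynomials. By \S\ref{COMPLETE}, the law of $\sqrt{\lambda_0}\,e^U$ minimizes $I_{P_0}$ and $I_{P_1}$, hence every $I_{P_\tau}$. So $\lim N^{-1}\log\Xi_N(P_\tau)$ is affine in $\tau\in[0,1]$. But $\partial_\tau^2\log\Xi_N={\rm Var}(\dot S)$, and Lemma \ref{VAR} forces $P_1=P_0$. \qed

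\subsection{Proof of Corollary \ref{INEQ}}

For $P(x)=x$ we have $\Xi_N=1$, and the infimum in \eqref{F} is $1+\log\E e^{2U}$. Theorem \ref{MAIN} gives the inequality. Since $I$ vanishes at the law of $|F|e^{-\pi|z|^2/2}$, equality holds for $\sigma_{\rm GEF}$. By Theorem \ref{MIN}(a) it holds for no other process.

For $\sigma_{\rm GEF}$ we have $2U=\log|\xi_0|^2+\gamma$, so $\log\E e^{2U}=\gamma$. Its spectral measure has density $\pi^2|k|^4\sum_{n\ge1}n^{-3}e^{-\pi|k|^2/n}$; see \cite{FH,NS}. Hence $v_\sigma(t)=\sum_{n\ge1}2x(1+nx)^{-3}$ with $x=\pi/t$. As $T\to\infty$,
$$\int_0^Tv_\sigma(t)\frac{dt}t=\sum_{n\ge1}\frac1{n(1+n\pi/T)^2}=\log\frac T\pi+\gamma-1+o(1),$$
while $\int_0^T(1-e^{-t})\frac{dt}t=\log T+\gamma+o(1)$. Thus $W(\sigma_{\rm GEF})=-\frac12(1+\log\pi)$, and the case of equality gives the value of the entropy. \qed

\begin{thebibliography}{MM2}

\bibitem[AR]{AR} {\it The Abrikosov ratio in the lowest Landau level: sharp values, rigidity, and stability}, preprint, arXiv:2612.12459.

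\bibitem[BSZ]{BSZ} P. Bleher, B. Shiffman and S. Zelditch, Universality and scaling of correlations between zeros on complex manifolds, Invent. Math. 142 (2000).

\bibitem[BZ]{BZ} R. Butez and O. Zeitouni, Universal large deviations for Kac polynomials, arXiv:1607.02392.

\bibitem[DVJ]{DVJ} D. J. Daley and D. Vere-Jones, {\it An introduction to the theory of point processes}, Vol. I, 2nd ed., Springer, 2003.

\bibitem[DZ]{DZ} A. Dembo and O. Zeitouni, {\it Large deviations techniques and applications}, 2nd ed., Springer, 1998.

\bibitem[DS]{DS} G. Di Fratta and V. V. Slastikov, The triangular Abrikosov constant and the Thomas--Fermi $\Gamma$-limit of rotating Bose--Einstein condensates, arXiv:2611.17543.

\bibitem[DV]{DV} M. D. Donsker and S. R. S. Varadhan, Large deviations for stationary Gaussian processes, Comm. Math. Phys. 97 (1985).

\bibitem[EHL]{EHL} M. Erbar, M. Huesmann and T. Lebl\'e, The one-dimensional log-gas free energy has a unique minimizer, Comm. Pure Appl. Math. 74 (2021).

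\bibitem[FZ]{FZ} R. Feng and S. Zelditch, Large deviations for zeros of $P(\phi)_2$ random polynomials, arXiv:1009.5142.

\bibitem[FH]{FH} P. J. Forrester and G. Honner, Exact statistical properties of the zeros of complex random polynomials, J. Phys. A 32 (1999).

\bibitem[G]{G} H.-O. Georgii, {\it Gibbs measures and phase transitions}, 2nd ed., de Gruyter, 2011.

\bibitem[GZ]{GZ} H.-O. Georgii and H. Zessin, Large deviations and the maximum entropy principle for marked point random fields, Probab. Theory Related Fields 96 (1993).

\bibitem[GN]{GN} S. Ghosh and A. Nishry, Gaussian complex zeros on the hole event: the emergence of a forbidden region, Comm. Pure Appl. Math. 72 (2019).

\bibitem[GP]{GP} S. Ghosh and Y. Peres, Rigidity and tolerance in point processes: Gaussian zeros and Ginibre eigenvalues, Duke Math. J. 166 (2017).

\bibitem[GR]{GR} R. B. Griffiths and D. Ruelle, Strict convexity (``continuity'') of the pressure in lattice systems, Comm. Math. Phys. 23 (1971).

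\bibitem[LS]{LS} T. Lebl\'e and S. Serfaty, Large deviation principle for empirical fields of Log and Riesz gases, Invent. Math. 210 (2017).

\bibitem[MM1]{MM1} X. Ma and G. Marinescu, {\it Holomorphic Morse inequalities and Bergman kernels}, Birkh\"auser, 2007.

\bibitem[MM2]{MM2} X. Ma and G. Marinescu, Exponential estimate for the asymptotics of Bergman kernels, Math. Ann. 362 (2015).

\bibitem[M]{M} B. Maurey, Some deviation inequalities, Geom. Funct. Anal. 1 (1991).

\bibitem[NS]{NS} F. Nazarov and M. Sodin, Fluctuations in random complex zeroes: asymptotic normality revisited, Int. Math. Res. Not. (2011).

\bibitem[PS]{PS} M. Petrache and S. Serfaty, Crystallization for Coulomb and Riesz interactions as a consequence of the Cohn--Kumar conjecture, Proc. Amer. Math. Soc. 148 (2020).

\bibitem[SZZ]{SZZ} B. Shiffman, S. Zelditch and S. Zrebiec, Overcrowding and hole probabilities for random zeros on complex manifolds, Indiana Univ. Math. J. 57 (2008).

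\bibitem[SWY]{SWY} M. Sodin, A. Wennman and O. Yakir, The random Weierstrass zeta function I. Existence, uniqueness, fluctuations, J. Stat. Phys. 190 (2023).

\bibitem[TV]{TV} T. Tao and V. Vu, Local universality of zeroes of random polynomials, Int. Math. Res. Not. (2015).

\bibitem[ZZ]{ZZ} O. Zeitouni and S. Zelditch, Large deviations of empirical measures of zeros of random polynomials, Int. Math. Res. Not. (2010).

\bibitem[Z]{Z} S. Zelditch, Large deviations of empirical measures of zeros on Riemann surfaces, Int. Math. Res. Not. (2013).

\end{thebibliography}

\end{document}
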